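\documentclass[11pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[colorlinks=true,allcolors=blue]{hyperref}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{fact}[theorem]{Fact}
\newcommand{\rank}{\mathrm{rank}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\eps}{\epsilon}

\title{Optimal Relative Error Streaming Quantile Estimation\\ via Credit Ledgers}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
A relative-error quantile sketch summarizes $n$ elements so that the rank of any query can be estimated within a factor $1\pm\eps$, except with probability $\delta$. Gribelyuk, Sawettamalya, Wu and Yu (2025) gave a sketch of size $\tilde O(\eps^{-1}\log(\eps n))$. Domes and Vesel\'y (2026) reduced the hidden factors and obtained full mergeability. For deterministic sketches, the best bound has been $O(\eps^{-1}\log^3(\eps n))$ since 2007.

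We show that the space complexity of this problem in the comparison model is
\[
\Theta\big(\eps^{-1}\log(\eps n)\cdot\min\{\log\log(1/\delta),\ \log(\eps n)\}\big)
\]
for every $\eps$ below an absolute constant and every $0\le\delta\le 1/3$. In particular, it is $\Theta(\eps^{-1}\log(\eps n))$ for constant $\delta$, and $\Theta(\eps^{-1}\log^2(\eps n))$ for deterministic algorithms. Our sketches are fully mergeable; the deterministic one needs a bound on $n$ for this.

The algorithms are built from a \emph{ledger}, a sorted list in which each gap has to collect credit before one of its endpoints may be discarded. Space is allocated by granting credit at a rate that grows exponentially along the list. Ledgers also give a deterministic, fully mergeable, additive-error sketch as small as the Greenwald--Khanna summary.
\end{abstract}

\section{Introduction}

In \emph{streaming quantile estimation}, an algorithm reads elements $x_1,\dots,x_n$ of an ordered universe and keeps only a few of them. Given a query $x$, it then has to estimate $\rank(x)=|\{i:x_i<x\}|$. We study comparison-based algorithms and measure space by the number of stored elements.

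For additive error $\pm\eps n$, Greenwald and Khanna~\cite{GK} achieve deterministic space $O(\eps^{-1}\log(\eps n))$, which is optimal~\cite{CV}. Karnin, Lang and Liberty~\cite{KLL} achieve $O(\eps^{-1}\log\log(1/\delta))$ with failure probability $\delta$. An additive guarantee says little about the tail of a distribution, which is often the part of interest. This motivates the \emph{relative error} guarantee $\pm\eps\cdot\rank(x)$, under which even an offline summary needs $\Omega(\eps^{-1}\log(\eps n))$ elements~\cite{CKMS05,CKLTV}.

For constant $\delta$, relative error was obtained in space $O(\eps^{-2}\log(\eps^2n))$ by Zhang et al.~\cite{ZLXKW} and in space $O(\eps^{-1}\log^{1.5}(\eps n))$ by Cormode et al.~\cite{CKLTV}. Gribelyuk, Sawettamalya, Wu and Yu~\cite{GSWY} introduced elastic compactors and reached
\[
O\big(\eps^{-1}\log(\eps n)\cdot\log(1/\eps)\cdot(\log\log n+\log(1/\eps))\cdot(\log\log(1/\delta))^3\big).
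\]
They asked for the optimal bound, for a fully mergeable sketch, and for the deterministic complexity. Domes and Vesel\'y~\cite{DV} recently gave a fully mergeable sketch with the best bound known so far,
\[
O\big(\eps^{-1}\log(\eps n)\cdot\log\log(1/\delta)\cdot(\log(1/\eps)+\log\log(\eps n)+\log\log(1/\delta))\big).
\]
We remove the last factor entirely.

\begin{theorem}\label{thm:main}
Let $0<\eps\le1$ and $0<\delta\le1/2$. There is a randomized, comparison-based, fully mergeable sketch whose estimate for any fixed query $x$ satisfies
\[
|\widehat{\rank}(x)-\rank(x)|\le\eps\cdot\rank(x)
\]
with probability at least $1-\delta$. The sketch needs no advance bound on $n$, and for every outcome of its coins it uses space
\[
O\big(\eps^{-1}\log(\eps n)\cdot\log\log(1/\delta)\big).
\]
\end{theorem}

\paragraph{Deterministic sketches.}
The same method closes the gap between the $O(\eps^{-1}\log^3(\eps n))$ algorithm of Zhang and Wang~\cite{ZW} and the $\Omega(\eps^{-1}\log^2(\eps n))$ lower bound of Cormode and Vesel\'y~\cite{CV}.

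\begin{theorem}\label{thm:det}
Let $0<\eps\le1$. There is a deterministic, comparison-based streaming algorithm with relative error $\eps$ on all queries and space $O(\eps^{-1}\log^2(\eps n))$. If a bound $N\ge n$ is known in advance, there is a fully mergeable such sketch of size $O(\eps^{-1}\log(\eps N)\log(\eps n))$.
\end{theorem}

\paragraph{Optimality.}
The earlier lower bounds with a $\log\log(1/\delta)$ factor~\cite{KLL,CV,DV} are proved by derandomization, taking $\delta<1/n!$. We give a direct argument that applies to every $\delta$.

\begin{theorem}\label{thm:lb}
There is a constant $\eps_0>0$ such that the following holds for $\eps\le\eps_0$, $0\le\delta\le1/3$ and $n\ge16/\eps$. Suppose a comparison-based streaming algorithm has relative error $\eps$ with probability at least $1-\delta$, for every stream of length $n$ and every fixed query. Then it uses space
\begin{equation}\label{eq:tight}
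\Omega\big(\eps^{-1}\log(\eps n)\cdot\min\{\log\log(1/\delta),\ \log(\eps n)\}\big).
\end{equation}
\end{theorem}

One streaming algorithm matches \eqref{eq:tight} without knowing $n$. It applies Theorem~\ref{thm:det} to the first $\lceil\eps^{-1}\log(1/\delta)\rceil$ elements and Theorem~\ref{thm:main} to the rest, and adds the two estimates.

\paragraph{All quantiles and additive error.}
We record two further consequences.

\begin{corollary}\label{cor:all}
Given $N\ge n$, there is a fully mergeable sketch that has relative error $\eps$ on all queries simultaneously with probability at least $1-\delta$, and uses space
$O\big(\eps^{-1}\log(\eps n)\cdot\log\log\frac{\log(\eps N)}{\eps\delta}\big)$.
\end{corollary}

\begin{corollary}\label{cor:add}
Given $N\ge n$, there is a deterministic, comparison-based, fully mergeable sketch with additive error $\eps n$ and space $O(\eps^{-1}\log(\eps N))$.
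\end{corollary}

\subsection{Further Related Work}

\paragraph{Mergeable sketches.}
Full mergeability was formalized by Agarwal et al.~\cite{ACHPWY}. The Greenwald--Khanna summary, simplified in~\cite{GSWY24}, is only known to be one-way mergeable. The best previous bound in the setting of Corollary~\ref{cor:add} was $O(\eps^{-1}\log^2(\eps N))$~\cite{MRL}; see the account in~\cite{DV}.

\paragraph{Bounded universes.}
Algorithms that inspect the values of elements are not subject to Theorem~\ref{thm:lb}. For such algorithms, see~\cite{CKMS06} for relative error and~\cite{GSW} for additive error.

\paragraph{Ideas we use.}
Hierarchies of compactors go back to~\cite{MRL,ACHPWY}. From~\cite{KLL} we take geometrically decreasing capacities and the replacement of the top levels by a deterministic summary. From~\cite{CKLTV} we take the protection of the smallest elements of a level, and the charging of harmful compactions to smaller elements. Splitting by rank scale and sharing memory among the scales is the strategy of~\cite{GSWY}. Our credits travel with elements through merges, as the marks of~\cite{DV} do. Our amortization resembles that of Misra and Gries~\cite{MG}. The lower bound follows~\cite{CV} in using a nested construction and in averaging space over time.

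\section{Technical Overview}

\subsection{Paying for Errors with Credit}
Keep a sorted list of weighted elements, and estimate a rank by the total weight below the query. To save space, remove an element and add its weight to a neighbor that is at least as heavy. Only queries in the gap between the two are affected. Each such move at least doubles the weight of the element carrying a given unit of weight. So if we move only weights below $2^\Lambda$, each unit moves at most $\Lambda$ times.

We give each gap an account, and permit a move only after the account has covered half of the weight to be moved. The error of a query $x$ is then at most twice the credit granted to gaps containing $x$. Conversely, credit is destroyed only in proportion to the weight moved. Thus the gaps to the left of $x$ can only ever receive about $\Lambda\cdot\rank(x)$ credit.

\subsection{Allocating Space}
When the list is too long, we grant credit to many gaps at once, doubling the amount after every $k$ gaps. The gap containing $x$ then receives an $O(1/k)$ fraction of what the gaps to its left receive. The error is therefore $O(\Lambda\cdot\rank(x)/k)$. The first $k$ gaps are an exception, but their grants are negligible once the list has $\Theta(k\log(\eps n))$ gaps. With $k=\Theta(\Lambda/\eps)$ and $\Lambda\approx\log(\eps n)$, this gives Theorem~\ref{thm:det}. No part of the list is ever assigned a capacity of its own.

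\subsection{Using Randomness}
For a query of rank $r$, weights below $\eps r/\mathrm{polylog}(1/\delta)$ can be handled by random compactions, whose errors cancel. Only $\lambda=O(\log\log(1/\delta))$ doublings remain for the deterministic method. However, the relevant weights depend on the final rank of the query, which is unknown while sketches are being merged. We therefore run random compactors at all levels, and copy the input of every $\lambda$-th level into a separate deterministic list. A query uses the compactors below one such level together with the list at that level.

The lists can share memory if they occupy disjoint ranges of values, so we truncate them to make this true. We must then show that truncation does not harm the query. For this we prove that, whatever the coins at the top levels, no element smaller than the query climbs more than $O(\lambda)$ levels beyond the level intended for it.

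\subsection{The Lower Bound}
The hard stream pushes increasing elements onto a stack. Occasionally, at one of $j$ time scales, it pops a random number of them. The algorithm learns the size of a pop only up to a gap between its stored elements, so it needs about $1/\eps$ elements for each time scale. There are fewer than $2^j$ pops, so their errors all point the same way with probability at least $3^{-2^j}$. This allows $j\approx\log\log(1/\delta)$. Running $\Theta(\log(\eps n))$ such streams side by side, one per rank scale, gives~\eqref{eq:tight}.

\section{Preliminaries}

We write $\log y$ for $\max\{1,\log_2y\}$.

\paragraph{The comparison-based model.}
An algorithm holds some input elements and some auxiliary data. It accesses elements, including the query, only by comparing two that it currently holds. A discarded element cannot be recovered. The lower bound allows unlimited auxiliary data, while our sketches use $O(1)$ numbers of $O(\log n)$ bits per stored element.

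We assume that all elements and the query are distinct. To arrange this, tag each element with its position, shifting the tags of the second operand in a merge, and let the query precede elements equal to it. A query is then simply a cut of the sorted input.

\paragraph{Merge trees.}
A sketch is \emph{fully mergeable} if its guarantees hold when it is built along any binary tree, fixed in advance, whose leaves are one-element sketches and whose internal nodes are merges. Streaming is the case in which every merge has a leaf as an operand. For the analysis we start with all $n$ leaves and execute the merges one at a time. At any \emph{moment} there is thus a forest of sketches, and the quantities we track are summed over this forest.

Fix a query $x$. As in~\cite{CKLTV}, an element is \emph{important} if it is smaller than $x$. We write $r$ for the rank of $x$ in the whole input.

\begin{fact}[Hoeffding's maximal inequality~\cite{Hoe}]\label{fact:hoe}
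If $\xi_1,\xi_2,\dots$ are independent uniform signs and $t,\theta>0$, then
$\Pr[\max_{s\le t}|\xi_1+\dots+\xi_s|\ge\theta]\le2\exp(-\theta^2/(2t))$.
\end{fact}

\section{Description of the Algorithm}

We first describe ledgers and the rule that grants them credit. The two lemmas about these are proved in Section~\ref{sec:ledgerproofs}. We then give the deterministic sketch and the randomized sketch. Each has an integer parameter $\Lambda\ge1$, and each uses
\begin{equation}\label{eq:k}
k=\lceil100(\Lambda+1)/\eps\rceil .
\end{equation}

\subsection{Ledgers}\label{sec:ledger}

A \emph{ledger} is a list of entries $(y_i,w_i,c_i)$ with elements $y_1<\dots<y_s$, positive integer \emph{weights} $w_i$, and \emph{credits} $c_i$. For $i<s$, entry $i$ owns the \emph{gap} $(y_i,y_{i+1})$. This gap has credit $c_i$ and \emph{price} $p_i=\min\{w_i,w_{i+1}\}$. We maintain
\begin{equation}\label{eq:inv}
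0\le c_i\le p_i\quad\text{and}\quad c_i<2^\Lambda\quad\text{for }i<s,\qquad c_s=0 .
\end{equation}
An entry is \emph{heavy} if its weight is at least $2^\Lambda$. Gap $i$ is \emph{open} if $i>k$ and $p_i<2^\Lambda$. An open gap is \emph{ripe} if $c_i\ge p_i/2$. The operations are as follows.

\begin{itemize}
\item \textsc{Grant}: add an amount in $[0,1/2]$ to the credit of an open gap that is not ripe.
\item \textsc{Delete}: remove an entry, and set the credit of its predecessor (if any) to zero.
\item \textsc{Absorb}: given a ripe gap, delete its lighter endpoint and add that weight to the other endpoint. Ties are broken arbitrarily.
\item \textsc{Compact}: given an open gap, delete both endpoints.
\item \textsc{Union}: interleave two ledgers in sorted order, each entry keeping its weight and credit. Then scan from left to right. While the current entry $a$ has a successor $y$ with $w_y<c_a$, remove $y$ together with its credit, add $w_y$ to $w_a$, and subtract $w_y$ from $c_a$. When this stops, move to the next remaining entry.
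\item \textsc{Insert} $y$: take the union with the one-entry ledger $(y,1,0)$.
\end{itemize}

A \emph{weighted ledger} never uses \textsc{Compact}. A \emph{compactor} never uses \textsc{Absorb}, and uses \textsc{Delete} only inside \textsc{Compact}. In a compactor all weights stay equal to $1$, because credits are at most $1$ and so \textsc{Union} moves no weight.

\paragraph{Error guarantee.}
Fix a query. A gap is a \emph{left gap} if both endpoints are important, and a \emph{crossing gap} if only its left endpoint is. For a ledger $L$ we define the following, each summed over all copies of $L$ in the merge tree up to the current moment.
\begin{itemize}
\item $r_L$ is the number of important elements inserted.
\item $W_L$ is the current total weight of important entries.
\item $P_L$ and $G_L$ are the total credit granted to left gaps and to crossing gaps, respectively.
\item For a weighted ledger, $D_L$ is the total weight moved, in either direction, between an important and an unimportant entry. For a compactor, $D_L$ is the number of compactions of ripe crossing gaps.
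\end{itemize}

\begin{lemma}\label{lem:ledger}
The operations preserve \eqref{eq:inv}, and the following hold at every moment.
\begin{enumerate}
\item[(a)] $D_L\le2G_L$.
\item[(b)] $P_L\le2(\Lambda+1)(r_L+D_L)$. For a compactor, $P_L\le2r_L$.
\item[(c)] In a weighted ledger, $W_L\le r_L+D_L$. If \textsc{Delete} has been applied to important entries only inside \textsc{Absorb}, then also $W_L\ge r_L-D_L$.
\item[(d)] The total credit granted to $L$ is at most $2(\Lambda+1)$ times the number of insertions.
\end{enumerate}
\end{lemma}

\subsection{Space Allocation}\label{sec:rounds}

Each ledger in a sketch has a \emph{level} $h\ge0$. A grant of $u$ in a ledger of level $h$ has \emph{value} $4^hu$. Credit is granted in \emph{rounds}. The sketch keeps the number $\rho$ of rounds performed so far, and a merge adds the counters of its operands. Put
\[
b=2\lceil\log(\rho+2)\rceil .
\]

A \emph{chain of width $\kappa$} is a sequence of $b\kappa$ open gaps, none of them ripe, possibly from different ledgers of the sketch. The gaps must be pairwise disjoint as open intervals and listed in increasing order, and their levels must be nondecreasing. A round on such a chain splits it into $b$ blocks of $\kappa$ consecutive gaps. It makes a grant of value $2^{t-b-1}$ to each gap of block $t$, for $t=1,\dots,b$, and then increments $\rho$. Every grant is at most $1/2$. The last block alone receives total value $\kappa/2$.

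\begin{lemma}\label{lem:round}
Fix a query of rank $r$ and a level $h$. Let $\mathcal R$ be any set of rounds in the merge tree, each having width at least $\kappa$ and a crossing gap of level at most $h$ in its chain. Let $V$ be the total value that these rounds grant to left gaps of level at most $h$. Then the total value they grant to crossing gaps is at most
\[
\frac{2V}{\kappa}+\frac rk .
\]
\end{lemma}

\subsection{The Deterministic Sketch}

Given $N\ge n$, let $\Lambda=\lceil\log(\eps N)\rceil$. The sketch is a single weighted ledger $L$ of level $0$, and it answers a query with $W_L$. To merge two sketches, take their union and repeat the following until neither rule applies.
\begin{enumerate}
\item If some gap is ripe, absorb it.
\item Otherwise, if there are at least $bk$ open gaps, run a round of width $k$ on the first $bk$ of them.
\end{enumerate}

\begin{proof}[Proof of Theorem~\ref{thm:det}]
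Each round grants at least $k/2$. Lemma~\ref{lem:ledger}(d) therefore gives $\rho\le4(\Lambda+1)n/k\le\eps n$. So the procedure terminates, and $b=O(\log(\eps n))$. There are at most $n/2^\Lambda\le1/\eps$ heavy entries. After a merge, the ledger thus has at most $bk+k+1/\eps+1$ entries, as required.

For the error, Lemmas~\ref{lem:ledger} and~\ref{lem:round} together with \eqref{eq:k} give
\[
D_L\le2G_L\le\frac{4P_L}{k}+\frac{2r}{k}\le\frac{8(\Lambda+1)}{k}(r+D_L)+\frac{2r}k\le0.08\,\eps(r+D_L)+0.01\,\eps r .
\]
Hence $|W_L-r|\le D_L\le\eps r$.

For a stream of unknown length, use the standard device of separate sketches for consecutive segments of lengths $\lceil2^{2^i}/\eps\rceil$, $i=0,1,\dots$, and add their estimates. Segment $i$ takes space $O(4^i/\eps)$, and it is reached only if $2^i\le2\log(\eps n)$. The total is $O(\eps^{-1}\log^2(\eps n))$.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:add}]
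Replace the second rule by the following: if there are at least $k$ open gaps, grant $1/2$ to each of the first $k$. The size is now $O(k)$. As before, this rule is applied at most $\eps n$ times in total. Each application adds at most $1/2$ to $G_L$, so $D_L\le2G_L\le\eps n$.
\end{proof}

\subsection{The Full Randomized Sketch}\label{sec:full}

Set $\lambda=3\lceil\log\ln(4/\delta)\rceil\ge6$ and $\Lambda=2\lambda+2$. Then $k=O(\lambda/\eps)$ and $\eps k\ge1500$. Also set
\[
k_d=\max\{50,\lceil k2^{-d/8}\rceil\},\qquad q=\max\{5\lambda,\ 8\lceil\log k\rceil\}.
\]
The numbers $k_d$ are nonincreasing and at most $k$. Since $q=O(k)$, we have $\sum_{0\le d<q}k_d=O(k)$.

\paragraph{Compactor hierarchy.}
For each $h\ge0$ there is a compactor $C_h$ of level $h$. Input elements enter $C_0$. When a gap of $C_h$ is compacted, a fair coin selects one of its endpoints, and that endpoint is inserted into $C_{h+1}$. We regard the compaction and the insertion as one step.

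Let $\mu_h$ be the first element of $C_h$, or $+\infty$ if $C_h$ is empty. A compaction never removes any of the first $k$ entries. Hence $\mu_h$ is the smallest element that has ever entered level $h$ of this sketch or of those merged into it, and $\mu_0\le\mu_1\le\cdots$.

An entry of $C_h$ has \emph{depth} $d$ if it lies in $[\mu_{h+d},\mu_{h+d+1})$. An open gap of $C_h$ is \emph{deep} if its left endpoint has depth at least $q$. For $0\le d<q$, \emph{diagonal $d$} is the set of open gaps, over all compactors, both of whose endpoints have depth $d$. The gaps of one diagonal are disjoint, and their levels are nondecreasing from left to right. In each compactor, at most $q$ open gaps are neither deep nor on a diagonal.

\paragraph{Top ledgers.}
Call a level \emph{tapped} if it is a multiple of $\lambda$. Each tapped level $h$ also has a weighted ledger $T_h$ of level $h$, and a \emph{cutoff} $z_h$ that is initially $+\infty$. Every element inserted into $C_h$ is inserted into $T_h$ as well.

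To \emph{trim} $T_h$, replace $z_h$ by the minimum of $z_h$, $\mu_{h+5\lambda}$, and the $k$-th heavy element of $T_h$ if there is one. Then delete all entries $y\ge z_h$. After trimming, $T_h$ lies within $[\mu_h,\mu_{h+5\lambda})$. We group the top ledgers into five \emph{banks} according to $h/\lambda\bmod5$. The gaps of one bank are then disjoint, and their levels are nondecreasing from left to right.

\paragraph{Merging.}
Take the unions of corresponding ledgers and the minima of corresponding cutoffs. Then repeatedly trim all top ledgers and apply the first applicable rule below, until none applies.
\begin{enumerate}
\item Absorb a ripe gap of a top ledger.
\item Compact a ripe or deep gap of a compactor.
\item If some diagonal $d$ has at least $bk_d$ gaps, run a round of width $k_d$ on the first $bk_d$ of them.
\item If some bank has at least $bk$ open gaps, run a round of width $k$ on the first $bk$ of them.
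\end{enumerate}
No gap is ripe when rule 3 or 4 is reached, so these rounds are run on valid chains.

\paragraph{Queries.}
For a tapped level $h$, define
\begin{equation}\label{eq:est}
R_h(x)=\sum_{j<h}2^jW_{C_j}+2^hW_{T_h}.
\end{equation}
Let $h(x)$ be the smallest tapped level with $x<z_h$. The sketch returns $\widehat{\rank}(x)=R_{h(x)}(x)$.

\section{Analysis of Ledgers and Rounds}\label{sec:ledgerproofs}

\subsection{Proof of Lemma~\ref{lem:ledger}}

\paragraph{Invariants.}
After a grant, $c_i<p_i/2+1/2\le p_i<2^\Lambda$. A deletion can only create a gap of credit zero, and raising a weight cannot violate \eqref{eq:inv}. This covers all operations except \textsc{Union}.

Consider an entry $a$ that survives a union. If $a$ was last in its own ledger, then it has no credit and removes nothing. Otherwise let $a^+$ be its successor in its own ledger. Since $c_a\le w_{a^+}$, the scan at $a$ stops no later than at $a^+$. Thus:
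\begin{quote}
$(*)$ Every entry removed by $a$ is smaller than $a^+$, and the new successor of $a$ exists and is at most $a^+$.
\end{quote}
In particular, the last survivor has credit zero. For every other survivor $a$, the stopping rule makes $c_a$ at most the weight of its successor. The bounds $0\le c_a\le w_a$ and $c_a<2^\Lambda$ clearly persist. So \eqref{eq:inv} is preserved.

We also note that whenever an entry of weight $w$ is moved, we have $w<2^\Lambda$ and the receiving entry has weight at least $w$. For \textsc{Absorb} this holds by definition. For \textsc{Union} it follows from $w<c_a\le w_a$ and $c_a<2^\Lambda$.

\paragraph{Part (a).}
Let $X$ be the credit currently held by crossing gaps. We show that $D_L+2X-2G_L$ never increases. Grants leave it unchanged, and deletions do not increase $X$. Absorbing or compacting a ripe crossing gap adds its price $p$ to $D_L$, and destroys at least $p/2$ of $X$. Other absorptions and compactions do not change $D_L$.

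In a union, weight moves only to the left. Let $a$ be an important survivor that removes an unimportant entry or ends up owning the crossing gap. By $(*)$, either $a$ had no credit or it owned a crossing gap before the union. It pays one unit of that credit for each unit of weight it receives. So $X$ decreases by at least the increase in $D_L$.

\paragraph{Part (b).}
Let $Y$ be the credit currently held by left gaps. We claim that $Y$ decreases only when an important entry is removed, and then by at most twice the weight of that entry.

Deleting an entry of weight $w$ destroys the credit of its two adjacent gaps, each at most $w$. If the entry is unimportant, neither of these is a left gap. In a union, $(*)$ shows that the surviving owner of a left gap still owns a left gap and removes only important entries. Removing an entry of weight $w$ costs $w$ credit and discards at most $w$ more. This proves the claim. Since $Y\le W_L$ by \eqref{eq:inv}, we obtain
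\begin{equation}\label{eq:P}
P_L\le W_L+2\sum_{\text{removals of important entries}}(\text{weight at the time of removal}).
\end{equation}

Regard each insertion as creating a token, and the weight of an entry as the number of tokens it carries. At most $r_L+D_L$ tokens are ever carried by important entries. Before the $t$-th move of a token, its entry has weight at least $2^{t-1}$ and less than $2^\Lambda$. So a token moves at most $\Lambda$ times, and afterwards it either remains or is discarded once. Each token thus contributes at most $2(\Lambda+1)$ to \eqref{eq:P}. In a compactor no token moves, and the right side of \eqref{eq:P} is at most $2r_L$.

\paragraph{Parts (c) and (d).}
Part (c) follows by counting tokens. Part (d) is part (b) for a query larger than all elements, for which every gap is a left gap and $D_L=0$. \qed

\subsection{Proof of Lemma~\ref{lem:round}}

A chain has at most one crossing gap. All gaps before it are left gaps, and their levels are no larger than its level. Suppose the crossing gap is in block $t\ge2$. It receives value $2^{t-b-1}$, while block $t-1$ receives at least $\kappa2^{t-b-2}$ in total. Such rounds therefore contribute at most $2V/\kappa$.

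Suppose instead that the crossing gap is in block $1$. It receives value $2^{-b}\le(\rho+2)^{-2}$. The gap is open, so the round takes place at a node of the merge tree that has at least $k$ important leaves below it. The minimal nodes with this property have disjoint sets of leaves, so there are at most $r/k$ of them. Every node with the property lies on the path from a minimal one to the root. The rounds on one such path have distinct values of $\rho$, and $\sum_{\rho\ge0}(\rho+2)^{-2}<1$. These rounds therefore contribute at most $r/k$. \qed

\section{Analysis of the Full Sketch}

\subsection{Space Bound}

\begin{lemma}\label{lem:space}
For every outcome of the coins, each merge terminates, and a sketch of $n$ elements has size $O(k\log(\eps n))$.
\end{lemma}

\begin{proof}
Let $\nu=\eps n+1$. At most $n/2^h$ elements are inserted into $C_h$, and $C_{h+1}$ stays empty unless this number exceeds $k$. Every nonempty level therefore has $2^h\le\max\{1,2n/k\}\le\nu$. By Lemma~\ref{lem:ledger}(d), the total value granted in all ledgers is at most
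\[
\sum_{h:\,2^h\le\nu}4^h\cdot4(\Lambda+1)\frac n{2^h}\le8(\Lambda+1)n\nu .
\]
A nonempty diagonal $d$ has $2^d\le\nu$. So every round has width at least $k/\nu$, and grants value at least $k/(2\nu)$. Hence $\rho\le16(\Lambda+1)n\nu^2/k\le\nu^3$, and $b=O(\log(\eps n))$. Every other rule removes an entry, and there are finitely many insertions. So the procedure terminates.

When it stops, the diagonals and the banks contain at most $b\sum_{d<q}k_d+5bk=O(bk)$ open gaps, and no gap is deep. Beyond these, each compactor has at most $k+q$ gaps and each top ledger at most $2k$. There are $O(\log(\eps n))$ nonempty levels, so the bound follows.
\end{proof}

The same bound holds during a merge, since each compaction reduces the number of compactor entries and adds at most one entry to a top ledger. Credits are dyadic rationals with $O(\log n)$ bits, because $b$ and all levels are $O(\log n)$.

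\subsection{Error of the Compactors}

Fix a query of rank $r\ge1$; a query of rank zero is answered exactly. Let $h^*$ be the smallest tapped level with $r\le k2^{h^*+2\lambda}$, and put $H=h^*+5\lambda-1$. By minimality,
\begin{equation}\label{eq:hstar}
h^*>0\quad\Longrightarrow\quad2^{h^*}<2^{-\lambda}r/k .
\end{equation}
Write $r_h=r_{C_h}$, $m_h=2^hr_h$ and $\bar m_h=\max_{j\le h}m_j$. Note that $m_0=r$.

Let $K_h$ be the number of compactions of crossing gaps in $C_h$. Give each of them the sign $+1$ if the important endpoint is selected, and $-1$ otherwise. Let $E_h$ be the sum of these signs. Then $2r_{h+1}+W_{C_h}=r_h+E_h$, and so
\begin{equation}\label{eq:tele}
\sum_{j<h}2^jW_{C_j}+m_h=r+\sum_{j<h}2^jE_j .
\end{equation}

Call a moment \emph{calm} if no important element has yet entered a level above $H$. The next lemma holds for every outcome of the coins.

\begin{lemma}\label{lem:count}
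At a calm moment, every $h\le H$ satisfies $2^hK_h\le18\cdot2^{(H-h)/8}\,\bar m_h/k$. If $H-h<q$, then moreover $2^hK_h\le18\,\bar m_h/k_{H-h}$.
\end{lemma}

\begin{proof}
If $H-h\ge q$, then $2^{(H-h)/8}\ge k$, and the trivial bound $K_h\le r_h$ suffices. So assume $H-h<q$. It is enough to prove the second bound, which implies the first.

Up to this moment $\mu_{H+1}$ has not been important in any sketch. So important entries of $C_h$ have always had depth at most $H-h$. This has two consequences. First, no crossing gap of $C_h$ was deep, so $K_h=D_{C_h}\le2G_{C_h}$. Second, every round that granted credit to a crossing gap of $C_h$ had width at least $k_{H-h}$.

Apply Lemma~\ref{lem:round} to these rounds. By Lemma~\ref{lem:ledger}(b),
\[
V\le\sum_{j\le h}4^j\cdot2r_j=2\sum_{j\le h}2^jm_j\le4\cdot2^h\bar m_h .
\]
Using $r\le\bar m_h$ and $k_{H-h}\le k$, we conclude that
\[
4^hK_h\le2\left(\frac{8\cdot2^h\bar m_h}{k_{H-h}}+\frac rk\right)\le\frac{18\cdot2^h\bar m_h}{k_{H-h}} .\qedhere
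\]
\end{proof}

We now define the only random event that we need. Whether a compacted gap is crossing is determined before its coin is tossed. We may therefore draw in advance, for each level, an infinite sequence of independent signs, and let the $t$-th crossing compaction of that level use the $t$-th sign. For $1\le a\le h^*$, put
\[
\sigma_a^2=36\,(r/k)^2\,2^{-(3\lambda+7a)/8},\qquad\theta_a=\frac{\eps r}{20}\,2^{-a/4}.
\]
Let $\mathcal E$ be the event that, for every level $h=h^*-a$ and every $t\le\sigma_a^2/4^h$, the first $t$ signs of level $h$ have a sum of absolute value at most $\theta_a/2^h$. Since $\eps k\ge1500$ and $2^{3\lambda/8}\ge\ln(4/\delta)$,
\[
\frac{\theta_a^2}{2\sigma_a^2}=\frac{(\eps k)^2}{28800}\,2^{3a/8}\,2^{3\lambda/8}\ge a\ln(4/\delta).
\]
Fact~\ref{fact:hoe} gives $\Pr[\neg\mathcal E]\le2\sum_{a\ge1}(\delta/4)^a\le\delta$. Note also that $\sum_a\theta_a\le\eps r/3$.

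\begin{lemma}\label{lem:calm}
On $\mathcal E$, every moment is calm. Moreover, at every moment and for every $h\le h^*$,
\[
m_h\le2r\qquad\text{and}\qquad\Big|\sum_{j<h}2^jE_j\Big|\le\eps r/3 .
\]
\end{lemma}

\begin{proof}
We first prove the two inequalities at any calm moment, by induction on $h$. They hold for $h=0$. Let $h=h^*-a$ with $a\ge1$, and suppose $\bar m_h\le2r$. Lemma~\ref{lem:count} and \eqref{eq:hstar} give
\[
4^hK_h\le2^{h^*-a}\cdot36\cdot2^{(5\lambda+a)/8}\,\frac rk\le\sigma_a^2 .
\]
So $2^h|E_h|\le\theta_a$ on $\mathcal E$. Adding this to the corresponding bounds for the lower levels gives the second inequality for $h+1$. The first then follows from \eqref{eq:tele}.

For $h^*\le h<H$ we ignore the signs. Here $H-h<q$ and $k_{H-h}\ge50$, so Lemma~\ref{lem:count} gives
\[
m_{h+1}\le m_h+2^hK_h\le(1+18/50)\,\bar m_h\le\sqrt2\,\bar m_h .
\]
Hence $m_H\le2r\cdot2^{(H-h^*)/2}$, and
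\[
r_H\le2r\,2^{-h^*}\,2^{-(5\lambda-1)/2}\le2k\,2^{2\lambda-(5\lambda-1)/2}\le k .
\]
With at most $k$ important entries, no copy of $C_H$ has an open gap with an important endpoint. The next step therefore cannot insert an important element above level $H$. The initial moment is calm, so all moments are.
\end{proof}

\subsection{Error of the Top Ledgers}

\begin{lemma}\label{lem:top}
On $\mathcal E$, the following hold in the final sketch.
\begin{enumerate}
\item[(a)] For every tapped $h\le h^*$ we have $R_h(x)\le(1+\eps)r$. If $x<z_h$, then also $R_h(x)\ge(1-\eps)r$.
\item[(b)] $x<z_{h^*}$.
\end{enumerate}
\end{lemma}

\begin{proof}
Fix a tapped $h\le h^*$. In this paragraph, sums range over the tapped levels $j\le h$ in the same bank as $h$. Put $\Delta=\sum_j4^jD_{T_j}$. We have $r_{T_j}=r_j$, and Lemma~\ref{lem:calm} gives $\sum_j4^jr_j\le4r2^h$. Apply Lemma~\ref{lem:round} to the rounds of this bank that have a crossing gap of level at most $h$. Together with Lemma~\ref{lem:ledger} and \eqref{eq:k}, this gives
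\[
\Delta\le2\sum_j4^jG_{T_j}\le\frac4k\sum_j4^jP_{T_j}+\frac{2r}k\le0.08\,\eps\,(4r2^h+\Delta)+0.01\,\eps r .
\]
Thus $\Delta\le\eps r2^h/2$, and in particular
\begin{equation}\label{eq:D}
2^hD_{T_h}\le\eps r/2 .
\end{equation}

By \eqref{eq:est} and \eqref{eq:tele},
\[
R_h(x)-r=\sum_{j<h}2^jE_j+2^h(W_{T_h}-r_h).
\]
The sum, now over all levels $j<h$, has absolute value at most $\eps r/3$. Lemma~\ref{lem:ledger}(c) gives $W_{T_h}-r_h\le D_{T_h}$. Cutoffs only decrease along the merge tree. So if $x<z_h$ at the end, no important entry was ever trimmed from a copy of $T_h$, and then also $W_{T_h}-r_h\ge-D_{T_h}$. With \eqref{eq:D}, this proves (a).

For (b), we check that neither of the two values to which $z_{h^*}$ can be lowered is ever important. The element $\mu_{h^*+5\lambda}=\mu_{H+1}$ is never important, by Lemma~\ref{lem:calm}. The counters $r_{h^*}$ and $D_{T_{h^*}}$ only increase, so at every moment
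\[
W_{T_{h^*}}\le r_{h^*}+D_{T_{h^*}}\le3r2^{-h^*}\le3k\,2^{2\lambda}<k2^\Lambda .
\]
Hence no copy of $T_{h^*}$ ever has $k$ important heavy entries.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
On $\mathcal E$, Lemma~\ref{lem:top}(b) gives $h(x)\le h^*$. Lemma~\ref{lem:top}(a) then shows that $R_{h(x)}(x)$ is within $\eps r$ of $r$. The event $\mathcal E$ has probability at least $1-\delta$. The space bound is Lemma~\ref{lem:space}, with $k=O(\eps^{-1}\log\log(1/\delta))$. No parameter of the sketch depends on $n$.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:all}]
We adapt the net argument of~\cite[Appendix B]{CKLTV}, taking care because our estimator need not be monotone. The level $h^*$ takes $O(\log(\eps n))$ values as the rank varies. So there is a set of $O(\eps^{-1}\log(\eps n))$ queries with the following property. Each query $x$ of positive rank lies between two of them, $x'\le x\le x''$, that have the same $h^*$ and satisfy $\rank(x'')\le(1+\eps)\rank(x')$.

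Run the sketch with failure probability $\Theta(\eps\delta/\log(\eps N))$. With probability at least $1-\delta$, Lemma~\ref{lem:top} then holds for all queries in the set. For $h=h(x)$ we have $h\le h(x'')\le h^*$ and $x'<z_h$. The function $R_h$ is monotone, so
\[
(1-\eps)\rank(x')\le R_h(x')\le R_h(x)\le R_h(x'')\le(1+\eps)\rank(x'').
\]
The relative error is thus at most $3\eps$, and we rescale $\eps$.
\end{proof}

\section{Lower Bound for Every Failure Probability}

We derive Theorem~\ref{thm:lb} from the following lemma.

\begin{lemma}\label{lem:lb}
Let $j,m\ge1$ be integers, $\eps\le1/20480$ and $B=\lceil1/\eps\rceil$. Suppose an algorithm stores at most $M$ elements. Suppose also that, on streams of length at most $B2^{j+m+1}$, it exceeds relative error $\eps$ on each fixed query with probability less than $3^{-2^j}/80$. Then $M=\Omega(jm/\eps)$.
\end{lemma}

\begin{proof}[Proof of Theorem~\ref{thm:lb}]
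Shorter streams can be padded with large elements. By taking the median of a constant number of copies, we may assume $\delta\le10^{-3}$. Let $m=\lfloor(\log(\eps n)-2)/2\rfloor\ge1$. Let $j\le m$ be the largest integer with $3^{-2^j}/80>\delta$; note that $j=1$ qualifies. Then $B2^{j+m+1}\le n$ and $j=\Omega(\min\{\log\log(1/\delta),\log(\eps n)\})$. Now apply Lemma~\ref{lem:lb}.
\end{proof}

The rest of this section proves Lemma~\ref{lem:lb}.

\paragraph{Construction of the hard input stream.}
The stream has $2^j$ \emph{epochs} and interleaves $m$ independent \emph{instances}. In each epoch, instance $\ell\in\{1,\dots,m\}$ receives $B2^\ell$ elements, for a total of $n_\ell=B2^{j+\ell}$. All elements of instance $\ell$ are smaller than all elements of instance $\ell+1$.

Within an instance, each element is either \emph{live} or \emph{dead}. A new element is live, and is placed in the order above all live elements and below all dead ones. From time to time we kill some of the most recent live elements. So if $a$ arrives before $a'$, then $a<a'$ exactly when $a$ is live as $a'$ arrives. The query $x_\ell$ is placed at the end, between the live and the dead elements of instance $\ell$. Its rank is the number of live elements plus $\sum_{\ell'<\ell}n_{\ell'}$, which is at most $2n_\ell$.

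A \emph{window} of an instance is a dyadic interval of $2^i$ epochs, with $1\le i\le j$. An instance has fewer than $2^j$ windows. Let $|I|$ be the number of elements that the instance receives in window $I$. Each window is \emph{active} independently with probability $\alpha=1/(8j)$.

A window $I$ is processed after the algorithm has read its last epoch, with smaller windows processed first. Let $A_I$ be the set of elements from the first half of $I$ that are live at this point. If $I$ is active, we choose $Y_I$ uniformly from $\{0,\dots,|A_I|\}$. We keep the earliest $Y_I$ elements of $A_I$, and kill all other live elements of $I$. This distribution does not depend on the algorithm.

\paragraph{Choosing an instance.}
Let $s_I$ be the number of elements from the first half of $I$ that the algorithm stores when $I$ is processed. It stores at least that many of them at the end of every epoch in the second half of $I$. For a given epoch, the windows that contain it in their second half have disjoint first halves. Averaging over epochs gives
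\[
\sum_\ell\sum_I\frac{|I|}{2n_\ell}\,s_I\le M .
\]
So we can fix an instance $\ell$ with
\[
\sum_I\frac{|I|}{jn_\ell}\,\E[s_I]\le\bar s:=\frac{2M}{jm}.
\]
The coefficients $|I|/(jn_\ell)$ sum to $1$. From now on we consider only the windows of this instance and the query $x_\ell$. Put $\eta=1/(8(4\bar s+1))$.

\paragraph{The algorithm misses much of each kill.}
Call $I$ \emph{sparse} if $|A_I|\ge|I|/4$ and $s_I\le4\bar s$. An element lies in $j$ windows. So the expected number of dead elements in the first half of $I$, just before $I$ is processed, is at most $j\alpha|I|/2=|I|/16$. By two applications of Markov's inequality, a window drawn with probability $|I|/(jn_\ell)$ is sparse with probability at least $1/2$.

Call $I$ \emph{maximal} if it is active and no larger window containing it is active. This has probability at least $\alpha(1-j\alpha)=7\alpha/8$. It is independent of $A_I$ and $s_I$, which are determined before $I$ or any window containing it is processed.

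Group the possible values of $Y_I$ according to which \emph{stored} elements of $A_I$ they keep. This gives at most $s_I+1$ ranges of consecutive integers. Let $\Gamma_I$ be the range containing $Y_I$. With conditional probability at least $1/2$,
\[
|\Gamma_I|\ge\frac{|A_I|+1}{2(s_I+1)},
\]
and for a sparse window this is at least $\eta|I|$.

Call $I$ \emph{good} if it is maximal and $|\Gamma_I|\ge\eta|I|$, and let $Z=\sum_{I\text{ good}}|I|$. Maximal windows are disjoint, so $Z\le n_\ell$. On the other hand,
\[
\E[Z]\ge jn_\ell\cdot\frac12\cdot\frac{7\alpha}8\cdot\frac12\ge\frac{n_\ell}{40}.
\]
It follows that $\Pr[Z\ge n_\ell/80]\ge1/80$.

\paragraph{Indistinguishability.}
Condition on the coins of the algorithm, on the other instances, on the set of active windows, and on $Y_I$ for every active window that is not maximal. This fixes $A_I$ for all maximal $I$. The remaining variables $Y_I$ are independent and uniform, and
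\[
\rank(x_\ell)=\text{constant}+\sum_{I\text{ maximal}}Y_I .
\]

Replace each of these $Y_I$ by any value in $\Gamma_I$. The outcome of a comparison can change only if it involves an element of some $A_I$ whose fate has changed, together with an element or query that arrives after $I$. By the definition of $\Gamma_I$, the algorithm has discarded every such element of $A_I$ by the end of $I$. By induction on time, its execution is unchanged. In particular, the ranges $\Gamma_I$ and the answer are unchanged.

Thus the boxes $\prod_I\Gamma_I$ partition the remaining probability space. On each box the variables $Y_I$ are independent and uniform, while $Z$ and the answer are constant.

\paragraph{Error analysis.}
Suppose for contradiction that $\eta>1280\,\eps$. Condition on a box with $Z\ge n_\ell/80$, and on $Y_I$ for the maximal windows that are not good.

For a good window, $\gamma=|\Gamma_I|\ge\eta B\ge4$. The lowest $\lceil\gamma/3\rceil$ values of $\Gamma_I$ are therefore at distance at least $(\gamma-1)/3\ge\gamma/4$ from the highest $\lceil\gamma/3\rceil$. Consider the event that every good window takes one of its low values, and the event that every good window takes one of its high values. Each has probability at least $3^{-2^j}$. Any rank possible under the second event exceeds any rank possible under the first by at least
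\[
\eta Z/4\ge\eta n_\ell/320>4\eps n_\ell .
\]
The permitted error is at most $2\eps n_\ell$, and the answer is fixed. So the answer is wrong throughout one of the two events. The overall failure probability is then at least $3^{-2^j}/80$, a contradiction.

Hence $\eta\le1280\,\eps$, that is, $4\bar s+1\ge1/(10240\,\eps)$. Since $\eps\le1/20480$, this gives $\bar s=\Omega(1/\eps)$, and so $M=jm\bar s/2=\Omega(jm/\eps)$. \qed

\section{Open Problems}

\paragraph{Update time.}
We have optimized only space. Our analysis bounds the total number of rounds by a polynomial in $\eps n$, and gives no good bound on the time for a single update. Can the optimal space be combined with polylogarithmic update time?

\paragraph{Deterministic merging without a length bound.}
The mergeable sketches in Theorem~\ref{thm:det} and Corollary~\ref{cor:add} choose $k$ from a bound $N$ on the final input size. We do not know whether the same space is achievable when no such bound is available.

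\paragraph{All quantiles at once.}
Theorem~\ref{thm:lb} concerns a single query. For constant $\delta$, it is open whether the extra factor that the union bound costs in Corollary~\ref{cor:all} is necessary.

\end{document}
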